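\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theoremIntro}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\TM}{\mathsf{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bw}{\boldsymbol{\lambda}}
\newcommand{\ov}{\overline}
\newcommand{\enorm}[1]{\|#1\|_{\exp}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Turing complete unforced Navier-Stokes flows]{Turing complete unforced Navier-Stokes flows in Euclidean space via multipole expansions}
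\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the incompressible Navier-Stokes equations on Euclidean $\R^3$, with no external force and any positive viscosity, are Turing complete. An input word is written as a pattern of eddies in the unit ball and added to a fixed Schwartz velocity field. The resulting solution is global, smooth and of finite energy, and it performs one step of a universal Turing machine per unit of time, forever. The configurations of the machine appear as the signs of multipole moments of the vorticity. Small localized errors in the initial datum do not affect the computation, and the tolerance does not depend on the running time. The proof shows that weak and distant shells of vorticity can add, multiply and integrate the multipole moments of a flow.
\end{abstract}

\maketitle

\section*{Significance Statement}

Viscous fluids have been shown to perform unbounded computations when the geometry of space is adapted to the program, or when an external force drives the fluid through it. This work shows that neither device is needed. An ideal preparation of the initial velocity is enough for a Navier-Stokes fluid of finite energy, left to itself in ordinary space, to run any algorithm for any number of steps. The logical operations are carried out by the nonlinear term of the equations. Thus undecidable questions arise even for freely decaying flows that stay smooth for all time.

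\section{Introduction}

Moore \cite{Moore} asked in 1991 whether hydrodynamics can compute. The question gained weight when Tao \cite{Tao16} suggested building logic gates, and eventually a self-replicating machine, out of an incompressible fluid. The equations he had in mind are the Navier-Stokes equations in Euclidean space,
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_t u+(u\cdot\nabla)u-\nu\Delta u=-\nabla p,\\
\dive u=0,\qquad u(\cdot,0)=u_0,
\end{cases}
\qquad (x,t)\in\R^3\times[0,\infty),
\end{equation}
with viscosity $\nu>0$, no force, and a smooth rapidly decreasing datum $u_0$.

Turing complete fluids have since been found in several other settings. For the Euler equations there are steady examples on a $3$-sphere with an adapted metric \cite{CMPP}, time-dependent examples on a manifold of high dimension \cite{CMP22}, and steady examples of infinite energy in Euclidean space \cite{CMP23}. The last paper also treats unforced viscous flows on the flat torus, but only for machines with a bounded tape. Dyhr, Gonz\'alez-Prieto, Miranda and Peralta-Salas \cite{DGMP} obtained Turing complete Navier-Stokes steady states by deforming a Riemannian metric. Their fields are harmonic, so viscosity does not act on them, and they ask whether time-dependent solutions can also be universal. Recent preprints of OpenAI \cite{OAI3,OAI6,OAI7} simulate arbitrary machines by viscous flows in flat domains. There the machine and its input are placed in an external force.

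In this article we prove that \eqref{eq:NS} itself is Turing complete. As in \cite{Tao17,CMP22}, the dynamical system that computes is the evolution of the velocity field. The input is encoded in the initial datum, and halting means that the solution enters an open set of velocity fields.

We need some notation. Let $\cS$ be the space of real divergence-free Schwartz vector fields on $\R^3$, and let $\omega=\curl u$ be the vorticity. Errors in the datum will be measured by
\[
\enorm{v}=\sup_{x}e^{|x|}\big(|\curl v(x)|+|\nabla\curl v(x)|\big).
\]
The memory of the computer consists of the \emph{multipole moments}
\begin{equation}\label{eq:Mk}
M_k[u_0](t)=-\ii\int_{\R^3}(x_1+\ii x_2)^k\,\omega_3(x,t)\,dx,\qquad k\ge1 .
\end{equation}
They are among the coefficients of the expansion of $u$ at spatial infinity. Given a Turing machine and a nonempty binary word $w$, we write $c_n(w)$ for the configuration after $n$ steps, recorded as a finite string of signs $\pm1$ (see Section~\ref{sec:Turing}).

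\begin{theoremIntro}\label{T:main}
Let $\nu>0$ and let $\TM$ be a Turing machine. There exist a field $H\in\cS$, fields $b_w\in\cS$ supported in the unit ball, integers $k_{n,i}$, open sets $U_{n,c}\subset L^2(\R^3;\R^3)$ and numbers $\varepsilon_\ell>0$ with the following properties. Let $w$ be a word of length $\ell$, and let $v\in\cS$ satisfy $\enorm v\le\varepsilon_\ell$. Then the solution of \eqref{eq:NS} with
\[
u_0=H+b_w+v
\]
is global, smooth and of finite energy, and for every $n\ge0$:
\begin{enumerate}
\item[(i)] the $i$-th entry of $c_n(w)$ is the sign of $\re M_{k_{n,i}}$ at time $t=n+1$;
\item[(ii)] $u(t)\in U_{n,c}$ for some $t\ge0$ if and only if $c=c_n(w)$.
\end{enumerate}
If $\nu$ is computable, all these objects are computable. In particular, the equations \eqref{eq:NS} are Turing complete, and there are a fixed $H$ and a fixed open set $U\subset L^2$ for which no algorithm decides, given $w$, whether the solution starting at $H+b_w$ enters $U$.
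\end{theoremIntro}

This answers the question of \cite{DGMP}, in the sense in which \cite{CMP22} answers it for the Euler equations, and with the Euclidean metric. The tolerance $\varepsilon_\ell$ depends only on the length of the input, so it covers computations that never halt. The mechanism is nonlinear. The moments \eqref{eq:Mk} vanish at $t=0$ and are conserved by the Stokes flow. Moreover, $b_w$ is an affine function of the bits of $w$ for each length $\ell$. Under a linear evolution the signs in (i) would therefore be threshold functions of these bits, and could not even give the sum of two of them modulo $2$.

Theorem~\ref{T:main} follows from a general flexibility property of the moments. Put
\[
\langle x\rangle=1+|x|,\qquad |f|_N=\sup_x\,\langle x\rangle^N|f(x)|,\qquad \|f\|_N=\max_{|\alpha|\le N}|\partial^\alpha f|_N .
\]
Let $\varepsilon_*$ be the threshold in $H^1$ for small data global existence, recalled in Section~\ref{sec:weights}. A set $\cK\subset\cS$ is a \emph{bounded family} if
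\begin{equation}\label{eq:family}
\sup_{u_0\in\cK}\|u_0\|_{H^1}<\varepsilon_*,\qquad \sup_{u_0\in\cK}\big(|\curl u_0|_N+|\nabla\curl u_0|_N\big)<\infty\quad\text{for all }N.
\end{equation}
Write $IF(t)=\int_0^tF(s)\,ds$. A \emph{signal} is a function $F[u_0](t)$ built from $M_1,M_2,\dots$ by finitely many complex linear combinations, products, conjugations and applications of $I$. These are the operations of Shannon's differential analyzer \cite{Shannon}, without feedback.

\begin{theoremIntro}[The display theorem]\label{T:display}
Let $F$ be a signal, $\cK$ a bounded family, $T,\delta>0$ and $N\ge2$. There exist $k\ge1$, $\Gamma>0$ and $h\in\cS$, with compact support in $\{|x|>1\}$ and $\|h\|_N<\delta$, such that $\cK+h$ is a bounded family and
\[
\big|\Gamma^{-1}M_k[u_0+h](t)-F[u_0](t)\big|<\delta\qquad\text{for all }u_0\in\cK,\ t\in[0,T].
\]
\end{theoremIntro}

The point is that one perturbation $h$ serves all $u_0\in\cK$. It is a finite sum of weak vortex shells of large radius. A shell is deformed by the far field of the rest of the fluid, and because it is so distant, this deformation dominates the moments of high order. We shape each shell so that a chosen moment responds to one term of the far field and ignores the others, including much larger ones.

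It is known that Navier-Stokes flows develop algebraic tails instantly, and these tails have been expanded in \cite{DS,BV,MT}. The closest analytic precedent for Theorem~\ref{T:display} is the work of Brandolese \cite{Br}, who chose data for which the leading term of the tail disappears near finitely many prescribed times. Keeping the records of a computation at separated scales, with a shrinking signal, appears for forced flows in \cite{OAI6}.

Section~\ref{sec:display} proves Theorem~\ref{T:display}. Section~\ref{sec:Turing} fixes our conventions on Turing machines, and Section~\ref{sec:main} proves Theorem~\ref{T:main}.

\section{Proof of the display theorem - Theorem~\ref{T:display}}\label{sec:display}

Throughout this section $\cK$ is a bounded family and $T>0$. All estimates are uniform for $u_0\in\cK$ and $t\in[0,T]$. We write $r=|x|$, $z=x_1+\ii x_2$ and $\ee=\nabla z=(1,\ii,0)$. Dot and cross products are complex bilinear.

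\subsection{Weighted estimates}\label{sec:weights}

We use the classical small data theorem, see \cite{Leray} and \cite[Chapters 6 and 7]{RRS}. There is a rational multiple $\varepsilon_*>0$ of $\nu$ such that every $u_0\in\cS$ with $\|u_0\|_{H^1}<\varepsilon_*$ generates a unique global solution of \eqref{eq:NS} that is continuous in time with values in every $H^s$. It satisfies the energy identity, and $\|\omega(t)\|_{L^2}$ is nonincreasing. Consequently
\begin{equation}\label{eq:decay}
\|u(t)\|_{L^6}\le C\varepsilon_*,\qquad \|\omega(t)\|_{L^2}^2\le\frac{\varepsilon_*^2}{2\nu t}.
\end{equation}
The vorticity solves $\partial_t\omega=\nu\Delta\omega+\curl(u\times\omega)$, and the Biot-Savart law gives $\|u\|_{L^\infty}\le C|\omega|_2$.

\begin{lemma}\label{L:weights}
For $N\ge2$ there is $C=C(\cK,T,N,\nu)$ such that
\[
|\omega(t)|_N\le C,\qquad |\omega(t)-\omega(0)|_N\le Ct^{1/4}.
\]
If $u_0'\in\cS$ is any datum with $\|u_0'\|_{H^1}<\varepsilon_*$, its vorticity $\omega'$ satisfies
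\begin{equation}\label{eq:stab}
|\omega'(t)-\omega(t)|_N\le C\,|\omega'(0)-\omega(0)|_N .
\end{equation}
\end{lemma}

\begin{proof}
Since $\langle x\rangle\le\langle y\rangle\langle x-y\rangle$, H\"older's inequality gives, for $0<\tau\le T$,
\[
|e^{\nu\tau\Delta}f|_N\le C|f|_N,\qquad
|e^{\nu\tau\Delta}\curl(a\times f)|_N\le C\tau^{-3/4}\min\{\|a\|_{L^6},\|a\|_{L^\infty}\}\,|f|_N .
\]
By Duhamel's formula and \eqref{eq:decay},
\[
|\omega(t)|_N\le C|\omega(0)|_N+C\int_0^t(t-s)^{-3/4}|\omega(s)|_N\,ds .
\]
The same holds, with the same constants, for the bounded weights $\min\{\langle x\rangle,L\}^N$, for which both sides are finite. The singular Gronwall inequality \cite[Lemma 7.1.1]{Henry} and the limit $L\to\infty$ give the first bound. The second follows from Duhamel's formula and $|e^{\nu t\Delta}f-f|_N\le Ct^{1/2}|\nabla f|_N$. Finally, $\xi=\omega'-\omega$ solves
\[
\partial_t\xi=\nu\Delta\xi+\curl\big(u'\times\xi+(u'-u)\times\omega\big),
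\]
where $\|u'\|_{L^6}\le C\varepsilon_*$ and $\|u'-u\|_{L^\infty}\le C|\xi|_N$. So $\xi$ satisfies the same integral inequality.
\end{proof}

It is important that the constant in \eqref{eq:stab} does not involve weighted norms of $u_0'$. Let $\psi(x,t)$ be smooth and of polynomial growth together with its derivatives. The rapid decay of $\omega$ justifies the identity
\begin{equation}\label{eq:weak}
\frac{d}{dt}\int\omega\cdot\psi=\int\omega\cdot(\partial_t\psi+\nu\Delta\psi)+\int(u\times\omega)\cdot\curl\psi .
\end{equation}

\subsection{The velocity at infinity}

Let $\mathsf R_\theta$ be the rotation by $\theta$ about the $x_3$-axis. A function $f$, or a vector field $\varphi$, has \emph{angular momentum} $m$ if $f(\mathsf R_\theta x)=e^{\ii m\theta}f(x)$, respectively $\varphi(\mathsf R_\theta x)=e^{\ii m\theta}\mathsf R_\theta\varphi(x)$. For $|m|\le l$ let $p_{lm}$ be the usual homogeneous harmonic polynomial of degree $l$ and angular momentum $m$, normalized so that $p_{ll}=z^l$ and $p_{l,-m}=\ov{p_{lm}}$. Its parity in $x_3$ is $(-1)^{l-m}$. Define
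\[
Y_{lm}=r^{-2l-1}p_{lm},\qquad \varphi_{lm}=\frac{\nabla p_{lm}\times x}{l+1},\qquad M_{lm}=\int\omega\cdot\varphi_{lm}.
\]
Then $\Delta\varphi_{lm}=0$ and $\curl\varphi_{lm}=\nabla p_{lm}$. We call the index $(k,k)$ \emph{sectoral} and abbreviate it to $k$. This agrees with \eqref{eq:Mk}: the fields $\varphi_k$ and $(0,0,-\ii z^k)$ have the same curl, and $\omega$ is orthogonal to gradients of polynomials. Integration by parts and \eqref{eq:weak} give
\begin{equation}\label{eq:Mdot}
M_{lm}(0)=\int u_0\cdot\nabla p_{lm}=0,\qquad \frac{d}{dt}M_{lm}=\int(u\times\omega)\cdot\nabla p_{lm}.
\end{equation}
Together with Lemma~\ref{L:weights}, this proves the following property for the $M_k$, and hence for all signals.

\begin{enumerate}
\item[(P)] A signal $F$ vanishes at $t=0$, and is bounded and Lipschitz in $t$, uniformly on $\cK\times[0,T]$. For $N$ large enough, $F[u_0+h]\to F[u_0]$ uniformly on $\cK\times[0,T]$ as $\|h\|_N\to0$.
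\end{enumerate}

We need the classical multipole expansion with its coefficients identified.

\begin{lemma}\label{L:far}
There are explicit constants $\kappa_{lm}>0$ such that, for every $L\ge1$ and $r\ge1$,
\[
u(x,t)=\sum_{l=1}^L\sum_{|m|\le l}a_{lm}(t)\,\nabla Y_{lm}(x)+O(r^{-L-3}),\qquad a_{lm}=-\kappa_{lm}\ov{M_{lm}} .
\]
\end{lemma}

\begin{proof}
Let $G_l(x,y)$ be the term of degree $l$ in the Taylor series in $y$ of $(4\pi|x-y|)^{-1}$. By the addition theorem for spherical harmonics,
\[
G_l(x,y)=\sum_m\kappa_{lm}Y_{lm}(x)\,\ov{p_{lm}(y)},\qquad\kappa_{lm}>0 .
\]
Put $A_l(x)=\int G_l(x,y)\,\omega(y)\,dy$ and $u^{(l)}=\curl A_l$. In the Biot-Savart integral, use Taylor's formula for $|y|\le r/2$ and the decay of $\omega$ for $|y|>r/2$. This gives $|u-\sum_{l\le L}u^{(l)}|\le C|\omega|_{L+5}\,r^{-L-3}$.

The field $A_l$ is harmonic. It is divergence-free because $\nabla_xG_l=-\nabla_yG_{l+1}$ and $\dive\omega=0$. So $u^{(l)}$ is curl-free. As it is homogeneous of degree $-l-2$, we have $u^{(l)}=-(l+1)^{-1}\nabla(x\cdot u^{(l)})$. By the rotation invariance of $G_l$,
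\[
x\cdot u^{(l)}=\int(x\times\nabla_xG_l)\cdot\omega\,dy=-\int(y\times\nabla_yG_l)\cdot\omega\,dy=(l+1)\sum_m\kappa_{lm}Y_{lm}\ov{M_{lm}} .
\]
This vanishes for $l=0$, and the lemma follows.
\end{proof}

\subsection{The effect of a distant shell}

To see how a perturbation changes $M_{lm}(t)$, we solve the adjoint equation $-\partial_s\psi=\nu\Delta\psi+\curl\psi\times u$ near infinity by a Dyson series. Its terms are indexed by strings of \emph{letters}. A letter $\lambda$ is either the symbol $\circ$ or a pair $(l,m)$ with $l\ge1$ and $|m|\le l$. It carries an operator $L_\lambda$ and a coefficient $a_\lambda(s)$:
\[
L_\circ\varphi=\Delta\varphi,\quad a_\circ=\nu;\qquad\quad L_{lm}\varphi=\curl\varphi\times\nabla Y_{lm},\quad a_{lm}=-\kappa_{lm}\ov{M_{lm}[u_0]} .
\]
For a string $\bw=(\lambda_1,\dots,\lambda_n)$ set
\[
L_{\bw}=L_{\lambda_n}\cdots L_{\lambda_1},\qquad
a_{\bw}(s,t)=\int_{s<s_n<\dots<s_1<t}a_{\lambda_1}(s_1)\cdots a_{\lambda_n}(s_n)\,ds_1\cdots ds_n .
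\]
The empty string has coefficient $1$. Appending a letter gives $-\partial_sa_{\bw\lambda}=a_\lambda(s)\,a_{\bw}$.

A vector field on $\R^3\setminus\{0\}$ has \emph{type} $(\sigma,\tau)$ if it is homogeneous of degree $\sigma+\tau$ and has angular momentum $\sigma-\tau$. Conjugation exchanges $\sigma$ and $\tau$. The field $\varphi_{lm}$ has type $(\frac{l+m}2,\frac{l-m}2)$, and
\begin{equation}\label{eq:types}
L_\circ\text{ lowers the type by }(1,1),\qquad L_{lm}\text{ lowers it by }\Big(\frac{l-m+3}2,\frac{l+m+3}2\Big).
\end{equation}
The \emph{parity} of a field refers to the reflection $x_3\mapsto-x_3$. It is preserved by $\Delta$ and by $\curl\curl$, and $L_{lm}$ multiplies it by $(-1)^{l-m}$.

Fix a smooth field $E$ on $\R^3\setminus\{0\}$ of definite parity and of type $(\sigma,\tau)$. Assume that $d=\sigma+\tau\ge2$ is an integer and that $B=\curl\curl E$ is not identically zero. For a homogeneous field $\varphi$ define
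\[
\Lambda(\varphi)=\|B\|_{L^2(\mathbb S^2)}^{-2}\int_{\mathbb S^2}\curl\curl\varphi\cdot\ov B\quad\text{if $\varphi$ has degree $d$},\qquad \Lambda(\varphi)=0\quad\text{otherwise}.
\]
Then $\Lambda(E)=1$. By orthogonality, $\Lambda$ vanishes on fields of any other type and on fields of the opposite parity.

\begin{lemma}\label{L:shell}
For $\mu\in\C$ there are fields $h_R\in\cS$, supported in $\{R<|x|<2R\}$, such that $\|h_R\|_{d+1}=O(R^{-1})$ as $R\to\infty$ and, for all $|m|\le l$ with $1\le l\le2d$,
\begin{multline}\label{eq:shell}
M_{lm}[u_0+h_R](t)-M_{lm}[u_0](t)\\
=\sum_{\bw\ne\emptyset}a_{\bw}(0,t)\Big(\mu\,\Lambda(L_{\bw}\varphi_{lm})+\ov{\mu\,\Lambda\big(\ov{L_{\bw}\varphi_{lm}}\big)}\Big)+O(R^{-1}).
\end{multline}
The sum is finite.
\end{lemma}

\begin{proof}
Choose a real $\rho\in C_c^\infty(1,2)$ with $\int\rho(r)\,r^{d+d'-2}\,dr=\delta_{dd'}$ for all integers $d'\in[d-1,2d]$. This is possible since distinct powers are linearly independent. Put
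\[
A=\frac{\rho(r)\,(\mu\ov B+\ov\mu B)}{\|B\|^2_{L^2(\mathbb S^2)}},\qquad h_R=\curl\big(R^{-d-1}A(x/R)\big).
\]
Then $\|h_R\|_{d+1}\le CR^{-1}$ and $|\curl h_R|_N\le C_NR^{N-d-3}$ for every $N$. Let $\varphi$ be homogeneous of integer degree $d'\in[d-1,2d]$. Two integrations by parts and polar coordinates give
\begin{equation}\label{eq:filter}
\int\curl h_R\cdot\varphi=R^{d'-d}\int A\cdot\curl\curl\varphi=\mu\Lambda(\varphi)+\ov{\mu\Lambda(\ov\varphi)} .
\end{equation}

For large $R$ we have $\|u_0+h_R\|_{H^1}<\varepsilon_*$. Let $u'$ and $\omega'$ be the velocity and vorticity of this datum, and put $\xi=\omega'-\omega$. By \eqref{eq:stab},
\begin{equation}\label{eq:xi}
|\xi(s)|_N\le C_NR^{N-d-3}\quad(N\ge2),\qquad \|u'-u\|_{L^\infty}\le CR^{-d-1}.
\end{equation}

Fix $t$. Let $\mathcal W$ be the set of nonempty strings that lower the degree $l$ to a value at least $d-1$. It is finite by \eqref{eq:types}, and every letter $(l',m')$ occurring in it has $l'\le l$. Let $\zeta$ be a smooth function that vanishes near $0$ and equals $1$ for $r\ge1$. Set
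\[
\psi(x,s)=\varphi_{lm}+\zeta\sum_{\bw\in\mathcal W}a_{\bw}(s,t)\,L_{\bw}\varphi_{lm},\qquad 0\le s\le t .
\]
Then $\psi(t)=\varphi_{lm}$ and $|\curl\psi|\le C\langle x\rangle^{l-1}$. We claim that
\begin{equation}\label{eq:res}
|\partial_s\psi+\nu\Delta\psi+\curl\psi\times u|\le C\langle x\rangle^{d-2}.
\end{equation}
For $r\le1$ all terms are bounded. For $r\ge1$, insert Lemma~\ref{L:far} with $L=l$. Its remainder contributes $O(r^{-4})$. The rest of $\nu\Delta\psi+\curl\psi\times u$ is the sum of the terms $a_\lambda a_{\bw}L_{\bw\lambda}\varphi_{lm}$, where $\bw\in\mathcal W\cup\{\emptyset\}$ and $\lambda$ is $\circ$ or a pair $(l',m')$ with $l'\le l$. The terms with $\bw\lambda\in\mathcal W$ cancel $\partial_s\psi$ exactly. The others have degree at most $d-2$. This proves \eqref{eq:res}.

Subtracting the identities \eqref{eq:weak} for $\omega'$ and $\omega$, we get
\[
\frac{d}{ds}\int\xi\cdot\psi=\int\xi\cdot(\partial_s\psi+\nu\Delta\psi+\curl\psi\times u)+\int\big((u'-u)\times\omega'\big)\cdot\curl\psi .
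\]
By \eqref{eq:xi} and \eqref{eq:res}, the first integral on the right is bounded by $C|\xi|_{d+2}\le CR^{-1}$. Since $l\le2d$, the second is bounded by
\[
CR^{-d-1}\big(|\omega|_{l+3}+|\xi|_{l+3}\big)\le CR^{-d-1}(1+R^{l-d})\le CR^{-1}.
\]
Thus the left side of \eqref{eq:shell}, which is $\int\xi(t)\cdot\psi(t)$, equals $\int\curl h_R\cdot\psi(0)+O(R^{-1})$. The term $\varphi_{lm}$ of $\psi(0)$ contributes nothing, because $\curl\curl\varphi_{lm}=0$. The other terms are evaluated by \eqref{eq:filter}. Strings outside $\mathcal W$ give degree less than $d$ and do not contribute to \eqref{eq:shell}.
\end{proof}

\subsection{Integrators and multipliers}

We now choose $E$ among the fields
\[
E_{\alpha,\beta}=z^\alpha r^\beta\,\ee\times x,\qquad \alpha\in\{0,1,2,\dots\},\quad\beta\in\mathbb Z .
\]
They all have the same parity, and $E_{\alpha,\beta}$ has type $(\alpha+1+\frac\beta2,\frac\beta2)$. Note that $\varphi_k=\frac{k}{k+1}E_{k-1,0}$. From $\ee\times(\ee\times x)=z\ee$, $x\times(\ee\times x)=r^2\ee-zx$ and $\curl(\ee\times x)=2\ee$ we obtain
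\[
\curl E_{\alpha,\beta}=(\alpha+\beta+2)z^\alpha r^\beta\ee-\beta z^{\alpha+1}r^{\beta-2}x .
\]
Also $\nabla Y_l=lz^{l-1}r^{-2l-1}\ee-(2l+1)z^lr^{-2l-3}x$. Hence the sectoral letters act by
\[
L_lE_{\alpha,\beta}=\big(\beta l-(2l+1)(\alpha+\beta+2)\big)E_{\alpha+l,\beta-2l-3},
\]
and in particular
\begin{align}
L_j\varphi_k&=-k(2j+1)\,E_{k+j-1,-2j-3},\label{eq:one}\\
L_lL_j\varphi_k&=k(2j+1)\big((2l+1)k-j-l-2\big)\,E_{k+j+l-1,-2j-2l-6}.\label{eq:two}
\end{align}
The field $E_{\alpha,\beta}$ is divergence-free, and the components of $z^\alpha\ee\times x$ are harmonic polynomials of degree $\alpha+1$. Therefore
\begin{equation}\label{eq:curlcurl}
\curl\curl E_{\alpha,\beta}=-\Delta E_{\alpha,\beta}=-\beta(\beta+2\alpha+3)\,E_{\alpha,\beta-2}.
\end{equation}
Put $\gamma_j=(2j+1)\kappa_j>0$, and call $(l+|m|)/2$ the \emph{height} of $(l,m)$.

\begin{proposition}[The integrator]\label{P:int}
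Let $j\ge1$, $k\ge2j+6$, $d=k-j-3$ and $\mu\in\C$. There are fields $h_R\in\cS$, supported in $\{R<|x|<2R\}$, with $\|h_R\|_{d+1}=O(R^{-1})$, such that adding $h_R$ to $u_0$ has the following effects, up to errors $O(R^{-1})$.
\begin{enumerate}
\item[(a)] $M_k$ changes by $\mu\,I\ov{M_j}$.
\item[(b)] $M_{lm}$ does not change if $l\le2d$ and $(l,m)$ has height less than $k$.
\item[(c)] For $1\le i\le2d-k$, $M_{k+i}$ changes by at most $C|\mu|$. The constant $C$ depends only on $j,k,T,\nu$ and on a bound over $\cK\times[0,T]$ for those $M_{lm}$ with $l\le i+j$ and height at most $\max\{i,j\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L:shell} to $E=k\gamma_jE_{k+j-1,-2j-3}$. It has type $(k-\frac32,-j-\frac32)$ and degree $d$. By \eqref{eq:curlcurl} we have $B\ne0$, since $\beta+2\alpha+3=2k-2$. Strings that begin with $\circ$ annihilate $\varphi_{lm}$. So every string that contributes lowers both entries of the type by at least $\frac32$.

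In case (b), both entries of the resulting type are less than $k-\frac32$. Neither the type of $E$ nor that of $\ov E$ is reached, and the sum in \eqref{eq:shell} vanishes.

Now start from $\varphi_{k+i}$ with $i\ge0$, which has type $(k+i,0)$. The type of $\ov E$ has a positive second entry, so it is not reached. A string reaches the type of $E$ only if it lowers the type by $(i+\frac32,j+\frac32)$. By \eqref{eq:types}, each of its letters $(l,m)$ then satisfies $l-m\le2i$ and $l+m\le2j$. This proves (c). For $i=0$ the only such string is the single sectoral letter $j$. Its coefficient is $-\kappa_jI\ov{M_j}$, and $L_j\varphi_k=-E/\kappa_j$ by \eqref{eq:one}. This proves (a).
\end{proof}

Call a signal \emph{displayable} if the conclusion of Theorem~\ref{T:display} holds for it, for all $\cK,T,\delta,N$.

\begin{proposition}\label{P:basic}
Every finite sum $\sum_i\mu_iI\ov{M_{j_i}}$ is displayable. So is, for every $s\ge2$,
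\[
Q_s=\sum_{j+l=s,\ j,l\ge1}\gamma_j\gamma_l\,(I\ov{M_j})(I\ov{M_l}).
\]
\end{proposition}

\begin{proof}
For the first claim, fix $k\ge2\max_ij_i+6+N$, and then $\Gamma$ so large that $|M_k|\le\delta\Gamma/2$ on $\cK\times[0,T]$. Add the shells of Proposition~\ref{P:int} with $(j,\mu)=(j_i,\Gamma\mu_i)$ one after another, each time to the family already obtained. By (a) and (b), $M_k$ changes by $\Gamma\sum_i\mu_iI\ov{M_{j_i}}$, up to an error that is as small as we wish when the radii are large.

For the second claim, let $k\ge2s+12+N$ and apply Lemma~\ref{L:shell} with $\mu=\Gamma$ and
\[
E=\tfrac12k^2E_{k+s-1,-2s-6}.
\]
This field has type $(k-3,-s-3)$ and degree $d=k-s-6\ge k/2$. We have $B\ne0$, since $\beta+2\alpha+3=2k-5$. Starting from $\varphi_k$, the type of $\ov E$ is again out of reach. A contributing string must lower the first entry of the type by exactly $3$, and it cannot begin with $\circ$. By \eqref{eq:types} there are three possibilities:
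\begin{itemize}
\item one letter $(l,m)$ with $l-m=3$;
\item one letter $(l,m)$ with $l-m=1$, followed by $\circ$;
\item two sectoral letters $j,l$, where the second entry of the type forces $j+l=s$.
\end{itemize}
The first two reverse the parity, so $\Lambda$ vanishes on them. By \eqref{eq:two}, $M_k$ changes by
\[
\Gamma\sum_{j+l=s}2\gamma_j\gamma_l\Big(1-\frac{s+2}{(2l+1)k}\Big)\,I\big(\ov{M_j}\,I\ov{M_l}\big)+O(R^{-1}).
\]
Since $I(f\,Ig)+I(g\,If)=(If)(Ig)$, the sum equals $Q_s+O(k^{-1})$, with a constant independent of $k$. It remains to take $k$, then $\Gamma$, and then $R$ large.
\end{proof}

The signal $Q_s$ mixes many products. To isolate one of them, we first copy its two factors into moments where they dominate.

\begin{proposition}[The multiplier]\label{P:mult}
For all $j_1,j_2\ge1$ the signal $(I^2M_{j_1})(I^2M_{j_2})$ is displayable.
\end{proposition}

\begin{proof}
Fix integers $b\ge2j_1+j_2+6+N$ and $a\ge b+2j_2+6$. Let $0<\theta<1$ and $\Gamma_1,\Gamma_2\ge1$. The implied constants below do not depend on $\theta$, $\Gamma_1$, $\Gamma_2$ or the radii of the shells.

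Add to $\cK$ an integrator $h_1$ with $(j,k,\mu)=(j_1,b,\Gamma_1)$. Take its radius so large that $\|h_1\|_N<\delta/3$ and all errors in Proposition~\ref{P:int} are less than $\theta$. Here $2d\ge b+j_2$. So the moments $M'$ of $u_0+h_1$ satisfy
\[
M_b'=\Gamma_1I\ov{M_{j_1}}+O(1),\qquad M'_{j_2}=M_{j_2}+O(\theta),
\]
and
\begin{equation}\label{eq:low}
M'_{lm}=O(1)\quad\text{if $l\le b+j_2$ and $(l,m)$ has height less than $b$.}
\end{equation}
Let $D\ge1$ bound $|M'_n|$ for all $n<a+b$. It depends on $h_1$ but not on $\Gamma_2$.

Next add to $\cK+h_1$ an integrator $h_2$ with $(j,k,\mu)=(j_2,a,\Gamma_2)$, with $\|h_2\|_N<\delta/3$ and errors less than $1$. Now $2d\ge a+b$. The moments $M''$ of $u_0+h_1+h_2$ satisfy
\[
M''_n=\begin{cases}
O(1),& n<b,\\
\Gamma_1I\ov{M_{j_1}}+O(1),& n=b,\\
O(D),& b<n<a,\\
\Gamma_2\big(I\ov{M_{j_2}}+O(\theta)\big)+O(D),& n=a,\\
O(\Gamma_2+D),& a<n<a+b.
\end{cases}
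\]
The last line is Proposition~\ref{P:int}(c). Its constant is controlled by \eqref{eq:low}, because $i=n-a<b$ and $j_2<b$.

In $Q_{a+b}$, an index larger than $a$ is paired with one smaller than $b$. An index strictly between $b$ and $a$ is paired with another such index. Therefore
\[
\frac{Q_{a+b}[u_0+h_1+h_2]}{2\gamma_a\gamma_b\Gamma_1\Gamma_2}=(I^2M_{j_1})(I^2M_{j_2})[u_0]+O\Big(\theta+\frac1{\Gamma_1}+\frac{D^2}{\Gamma_2}\Big).
\]
Choose $\theta$ and $\Gamma_1$, then $h_1$, then $\Gamma_2$ and $h_2$, so that the error is less than $\delta/2$. Finally, display $Q_{a+b}$ on the family $\cK+h_1+h_2$ by Proposition~\ref{P:basic}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:display}}

Let $\cD$ be the set of displayable signals. It has three closure properties.
\begin{enumerate}
\item[(A)] If $F_1,\dots,F_n\in\cD$, then $\sum_i\mu_iI\ov{F_i}\in\cD$.
\item[(B)] If $F_1,F_2\in\cD$, then $(I^2F_1)(I^2F_2)\in\cD$.
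\item[(C)] A signal belongs to $\cD$ if, on each set $\cK\times[0,T]$, it is a uniform limit of elements of $\cD$.
\end{enumerate}
Property (C) is clear. For (A) and (B), let $\theta>0$. Display $F_1$ on $\cK$ by a field $h_1$, then $F_2$ on $\cK+h_1$ by a field $h_2$, and so on. Apply (P) to the $F_i$ and to the moments already in use. It shows that each new field can be taken so small that the sum $h$ satisfies
\[
\big|\Gamma_i^{-1}M_{k_i}[u_0+h]-F_i[u_0]\big|<\theta\quad\text{for all }i.
\]
Up to $O(\theta)$, the signals in (A) and (B) then equal $\sum_i\mu_i\Gamma_i^{-1}I\ov{M_{k_i}}$ and $(\Gamma_1\Gamma_2)^{-1}(I^2M_{k_1})(I^2M_{k_2})$, evaluated at $u_0+h$. These are displayed on $\cK+h$ by Propositions~\ref{P:basic} and~\ref{P:mult}.

Next we remove the extra integrations. For any signal $F$ and any $n_0\ge1$,
\begin{equation}\label{eq:undo}
F\text{ is a uniform limit on $\cK\times[0,T]$ of linear combinations of }I^{n_0}F,\ I^{n_0+2}F,\dots
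\end{equation}
Indeed, extend $F$ by zero to $t<0$. By (P) it stays uniformly Lipschitz, so its convolution with $\theta^{-1}\mathbf 1_{[0,\theta]}$ converges to it uniformly as $\theta\to0$. The operator $I^n$ is convolution with $t^{n-1}/(n-1)!$, and the polynomials $t^{n_0-1}P(t^2)$ are dense in $L^1(0,T)$. This gives \eqref{eq:undo}.

Let each of $F$ and $G$ be either an element of $\cD$ or one of the $M_j$. By Proposition~\ref{P:basic} and (A), $I^n\ov F\in\cD$ for odd $n$ and $I^nF\in\cD$ for even $n\ge2$, and likewise for $G$. By (A), every linear combination of the $I^nF$ and $I^nG$ with even $n\ge2$ is in $\cD$. By \eqref{eq:undo} and (C), so is every linear combination of $F$ and $G$. Thus $\cD$ is a vector space containing all the $M_j$.

Now let $F,G\in\cD$. Applying \eqref{eq:undo} to $\ov F$ with $n_0=1$ gives $\ov F\in\cD$, and then (A) gives $IF\in\cD$. With $n_0=2$, it shows that $F$ and $G$ are uniform limits of signals in $I^2\cD$. So $FG\in\cD$ by (B) and (C). Hence every signal is displayable. \qed

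\begin{remark}\label{R:effective}
The proof is an algorithm. Suppose that $\nu$, $T$, $\delta$ and the coefficients of $F$ are computable, and that we are given computable bounds in \eqref{eq:family}. Every constant above comes from the H\"older, Gronwall or Taylor inequalities applied to explicit functions, so it can be computed from these bounds. The profile $\rho$ can be taken as a fixed bump function times a polynomial, found from an invertible Gram system. Each choice of $k$, $\Gamma$, $\theta$ or $R$ amounts to an explicit inequality such as $C/R<\delta$. The polynomials in \eqref{eq:undo} can be found by search. Thus $k$, a rational $\Gamma$, and $h$ are computable. They depend on $\cK$ only through the given bounds, and finding them does not involve solving \eqref{eq:NS}.
\end{remark}

\section{Turing Complete Dynamical Systems}\label{sec:Turing}

\subsection{Turing machines as Boolean recursions}

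Our machines have finitely many states, a tape indexed by $\mathbb Z$ with symbols $0$, $1$ and blank, and a head that moves by at most one cell per step. The input $w=w_1\dots w_\ell$, with $\ell\ge1$, occupies the cells $0,\dots,\ell-1$. All other cells are blank, and the head starts at $0$. Once the machine halts, its configuration no longer changes.

After $n$ steps, the cells outside $[-n,n]$ are untouched. We let $c_n(w)$ record, for each cell in $[-n,n]$, its symbol, whether the head is there, and if so the state. One further bit records whether $\ell\le n+1$, that is, whether this window contains the whole input. Using a fixed number of signs per cell, we regard $c_n(w)$ as an element of $\{-1,1\}^{m_n}$. This is the usual tableau of a computation \cite{Cook}.

We encode the input by the binary sequence
\[
y(w)=(y_1,y_2,\dots)=(1,w_1,1,w_2,\dots,1,w_\ell,0,0,\dots).
\]
The initial symbol in cell $i-1\ge0$ is $y_{2i}$ if $y_1=y_3=\dots=y_{2i-1}=1$, and blank otherwise. This rule ignores $y_j$ for $j>2\ell+1$. Each step of the machine updates a cell from its own record and those of its two neighbours. So the transition table gives explicit Boolean maps $G_n$ with
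\begin{equation}\label{eq:rec}
c_n(w)=G_n\big(c_{n-1}(w),y_1,\dots,y_{2n+4}\big),\qquad n\ge0,
\end{equation}
where $c_{-1}$ is empty. The identity remains true if the $y_j$ with $j>2\ell+1$ are changed arbitrarily.

We extend $G_n$ to real arguments. First interpolate it by a map that is affine in each variable. Then precompose each variable with a piecewise linear function, with values in $[-1,1]$ or $[0,1]$ as appropriate, that rounds to a Boolean value every number within $\frac14$ of it. The resulting continuous map $\widehat G_n$ satisfies
\begin{equation}\label{eq:round}
\widehat G_n(X,Z)=c_n(w)
\end{equation}
whenever $|X_i-c_{n-1}(w)_i|\le\frac14$ for all $i$ and $|Z_j-y_j|\le\frac14$ for all $j\le\min\{2\ell+1,2n+4\}$. No condition is needed on the other $Z_j$, because a multiaffine map that is constant on the vertices of a cube is constant on the cube.

\subsection{Turing completeness}

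We use the notion of \cite[Definition 3.2]{DGMP}, applied as in \cite{CMP22} to the evolution of the velocity field.

\begin{definition}
The equations \eqref{eq:NS} are \emph{Turing complete} if, for some universal machine, one can compute from each input $w$ a datum $u_0^w$ with a global solution, and from each finite tape $t^*$ an open set $U_{t^*}$ of velocity fields, so that the solution starting at $u_0^w$ meets $U_{t^*}$ exactly when the machine halts on $w$ with output $t^*$.
\end{definition}

Computability is meant in the sense of computable analysis \cite{Wei}. Our data can be approximated effectively in every seminorm $\|\cdot\|_N$. Each $U_{n,c}$ is a finite intersection of half-spaces defined by computable test fields in $C_c^\infty$. We take for $U_{t^*}$ the union of the $U_{n,c}$ over the decidable set of pairs for which $c$ shows the halting state, the tape $t^*$, and a window containing the whole input. Theorem~\ref{T:main}(ii) then implies Turing completeness, and the halting set in that theorem is $U=\bigcup_{t^*}U_{t^*}$.

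\section{Proof of the main theorem - Theorem~\ref{T:main}}\label{sec:main}

\subsection{Writing the input}

All moments vanish at $t=0$, so we store the input in their initial slopes. For $u_0\in\cS$ and $k\ge2$, \eqref{eq:Mdot} and integration by parts give
\begin{equation}\label{eq:slope}
S_k(u_0):=\frac{dM_k}{dt}(0)=\int(u_0\times\curl u_0)\cdot\nabla z^k=k(k-1)\int z^{k-2}(\ee\cdot u_0)^2 .
\end{equation}
By \eqref{eq:Mdot} and Lemma~\ref{L:weights}, uniformly on any bounded family,
\begin{equation}\label{eq:taylor}
M_k(t)=tS_k(u_0)+O(t^{5/4}),\qquad 0\le t\le1 .
\end{equation}
The first integral in \eqref{eq:slope} also shows that, for $\enorm v\le1$,
\begin{equation}\label{eq:slopestab}
|S_k(u_0+v)-S_k(u_0)|\le C_k\big(1+|\curl u_0|_{k+3}\big)\enorm v .
\end{equation}

For $j\ge1$ choose a real, nonzero, computable $\rho_j\in C_c^\infty(2^{-j},2^{1-j})$, and define
\[
b_j=\rho_j(r)\;x\times\nabla\re z^j,\qquad b_w=\sum_jy_j(w)\,b_j .
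\]
These fields are divergence-free, and the sum is finite. We take the $\rho_j$ so small that $\sum_j\|b_j\|_2\le1$ and $\sum_j\|b_j\|_{H^1}\le\varepsilon_*/4$. A direct calculation gives $\ee\cdot b_j=\ii j\rho_j\,x_3\,\ov z^{\,j-1}$. Hence $S_k(b_j)=0$ for $k\ne2j$, and $S_{2j}(b_j)=-q_j$ for some $q_j>0$. The $b_j$ have disjoint supports. So, for every $H'\in\cS$ that vanishes in the unit ball,
\begin{equation}\label{eq:input}
S_{2j}(H'+b_w)=S_{2j}(H')-q_j\,y_j(w).
\end{equation}

We always have $y_1(w)=1$, and $\|v\|_{H^1}\le C\enorm v$. We can therefore fix $\varepsilon_0\in(0,1)$ with the following property. If $H'$ is as above, $\|H'\|_5\le\varepsilon_0$ and $\enorm v\le\varepsilon_0$, then $u_0=H'+b_w+v$ satisfies
\begin{equation}\label{eq:ref}
\|u_0\|_{H^1}\le\varepsilon_*/2,\qquad|S_2(u_0)|\ge q_1/2 .
\end{equation}
Let $\cK_0$ be the set of all fields $b_w+v$, with $w$ arbitrary, $v\in\cS$ and $\enorm v\le\varepsilon_0$. It is a bounded family.

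\subsection{A clock}

Let $\cK$ be a bounded family on which \eqref{eq:ref} holds. Let $\cC(\cK,T)$ be the uniform closure of the signals, regarded as functions on $\cK\times[0,T]$. The conclusion of Theorem~\ref{T:display}, for this $\cK$ and $T$, clearly extends to every $F\in\cC(\cK,T)$. This space is closed under $I$.

\begin{lemma}\label{L:clock}
Let $F_1,\dots,F_n\in\cC(\cK,T)$, and let $\Phi\colon[0,T]\times\C^n\to\C$ be continuous with $\Phi(0,0)=0$. Then $\Phi(t,F_1,\dots,F_n)\in\cC(\cK,T)$.
\end{lemma}

\begin{proof}
Suppose first that $\Phi$ does not depend on $t$. On bounded sets it is a uniform limit of polynomials, without constant term, in its variables and their conjugates. This proves the claim in that case.

The same argument gives the general case once we know that $t\in\cC(\cK,T)$. By \eqref{eq:taylor} and \eqref{eq:ref}, there is $t_0>0$ such that $|M_2(t)|\ge q_1t/4$ on $\cK\times[0,t_0]$. So the signal $J=I(|M_2|^2)$ satisfies $J(t)\ge q_1^2\min\{t,t_0\}^3/48$. The functions $I(\min\{LJ,1\})$ belong to $\cC(\cK,T)$ by the first case, and they converge uniformly to $t$ as $L\to\infty$.
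\end{proof}

In particular, if $\rho$ is continuous and $\rho(0)=0$, then $I(\rho M_k)\in\cC(\cK,T)$. This function samples $M_k$ on the support of $\rho$ and keeps the result afterwards.

\subsection{Adding infinitely many registers}

We construct $H=\sum_{g\ge1}h_g$ one term at a time. Put $H_0=0$, $H_g=h_1+\dots+h_g$ and $\cK_g=\cK_0+H_g$. At step $g$ we will specify a \emph{horizon} $T_g$ and a real \emph{target} $F_g\in\cC(\cK_{g-1},T_g)$. We regard $F_g$ as a function of $t$ and of the element $b_w+v$ of $\cK_0$. Given these, we proceed as follows.

\begin{enumerate}
\item Theorem~\ref{T:display} gives $h_g$, $k_g$ and $\Gamma_g$ such that, for data in $\cK_g$, the function $\Gamma_g^{-1}\re M_{k_g}$ is within $\frac1{12}$ of $F_g$ on $[0,T_g]$. We call it the $g$-th \emph{register}.
\item We choose a real cutoff $\zeta_g\in C_c^\infty(\R^3)$ and define the \emph{probe}
\[
P_g(u)=\Gamma_g^{-1}\re\int u\cdot\curl(\zeta_g\varphi_{k_g})=\Gamma_g^{-1}\re\int\omega\cdot\zeta_g\varphi_{k_g}.
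\]
It is a continuous linear functional of $u\in L^2$. By Lemma~\ref{L:weights}, if $\zeta_g=1$ on a large enough ball, the probe is within $\frac1{12}$ of the register on $\cK_g\times[0,T_g]$.
\item In step (1) we require that $\|h_g\|_{g+5}\le2^{-g}\varepsilon_0$. We also require that adding $h_g$ changes each earlier register and probe by at most $2^{-g}/12$, up to its own horizon. By \eqref{eq:stab}, this holds when a single seminorm of $h_g$ is small enough, which Theorem~\ref{T:display} allows.
\end{enumerate}

The series for $H$ converges in $\cS$. All the families $\cK_g$, and $\cK_\infty=\cK_0+H$, are bounded and satisfy \eqref{eq:ref}. We sum the errors, using \eqref{eq:stab} to pass to the limit. For data in $\cK_{g'}$ with $g\le g'\le\infty$, this gives
\begin{equation}\label{eq:valid}
\big|\Gamma_g^{-1}\re M_{k_g}(t)-F_g(t)\big|\le\tfrac14,\qquad\big|P_g(u(t))-F_g(t)\big|\le\tfrac14,\qquad0\le t\le T_g .
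\end{equation}

\subsection{Proof of Theorem~\ref{T:main}}

We group the registers into stages $n=0,1,2,\dots$. Stage $n$ consists of a timer, followed by one register for each of the $m_n$ entries of $c_n$. For the latter we write $k_{n,i}$, $\Gamma_{n,i}$, $P_{n,i}$ and $F_{n,i}$.

\smallskip
\emph{The timer.} Its horizon is $n+1$ and its target is $\min\{t,1\}$, which is allowed by Lemma~\ref{L:clock}. Denote its probe by $P_n^*$. By the Cauchy-Schwarz inequality, $|P_n^*(u)|\le C_n\|\omega\|_{L^2}$. So \eqref{eq:decay} gives an integer $\Theta_n\ge n+2$ such that every solution with $\|u_0\|_{H^1}<\varepsilon_*$ satisfies
\begin{equation}\label{eq:timer}
P_n^*(u(t))>\tfrac12\quad\Longrightarrow\quad t\le\Theta_n .
\end{equation}

\smallskip
\emph{The configuration.} The other registers of stage $n$ have horizon $\Theta_n$. Suppose that the $i$-th of them is added at step $g$. Let $\chi_n$ be the piecewise linear function that is $0$ on $[0,n+\frac12]$ and $1$ on $[n+1,\infty)$. The target is
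\begin{equation}\label{eq:target}
F_{n,i}(t)=\chi_n(t)\;\widehat G_n\big(X(t),Z(t)\big)_i ,
\end{equation}
where, with all moments evaluated on $\cK_{g-1}$,
\[
X_{i'}=\Gamma_{n-1,i'}^{-1}\re I\big(\eta\,M_{k_{n-1,i'}}\big),\qquad
Z_j=q_j^{-1}\re\Big(S_{2j}(H_{g-1})-I\big(\tilde\eta\,M_{2j}\big)\Big).
\]
For $n=0$ there are no variables $X$. The function $\eta\ge0$ is continuous, is supported in $(n,n+\frac12)$, and has integral $1$. The function $\tilde\eta\ge0$ is continuous, is supported in $(0,t_1)$, and satisfies $\int s\,\tilde\eta(s)\,ds=1$. By \eqref{eq:taylor} we can choose $t_1<\frac12$ so that
\begin{equation}\label{eq:sample}
\Big|\int\tilde\eta\,M_{2j}\,ds-S_{2j}(u_0)\Big|\le\frac{q_j}8\qquad\text{for }u_0\in\cK_{g-1},\ j\le2n+4 .
\end{equation}
Since $\chi_n(0)=0$, Lemma~\ref{L:clock} shows that \eqref{eq:target} belongs to $\cC(\cK_{g-1},\Theta_n)$. This completes the definition of $H$.

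\smallskip
\emph{The tolerance.} The sequence $(H_g)$ is bounded in $\cS$. By \eqref{eq:slopestab}, there is $\varepsilon_\ell\in(0,\varepsilon_0]$ such that $\enorm v\le\varepsilon_\ell$ implies
\begin{equation}\label{eq:tol}
|S_{2j}(H_g+b_w+v)-S_{2j}(H_g+b_w)|\le\frac{q_j}8\qquad\text{for all $g$, all $w$ and all }j\le2\ell+1 .
\end{equation}

\smallskip
\emph{The simulation.} Fix a word $w$ of length $\ell$ and $v\in\cS$ with $\enorm v\le\varepsilon_\ell$. By \eqref{eq:ref}, the solution with datum $H+b_w+v$ is global, smooth and of finite energy. We prove by induction on $n$ that
\begin{equation}\label{eq:claim}
F_{n,i}(t)=\chi_n(t)\,c_n(w)_i\qquad\text{for }0\le t\le\Theta_n .
\end{equation}
Both sides vanish for $t\le n+\frac12$, so let $t>n+\frac12$. By \eqref{eq:input}, \eqref{eq:sample} and \eqref{eq:tol}, we have $|Z_j(t)-y_j|\le\frac14$ for $j\le\min\{2\ell+1,2n+4\}$. If $n\ge1$, the support of $\eta$ lies in $[n,\Theta_{n-1}]$, where $\chi_{n-1}=1$. The induction hypothesis and \eqref{eq:valid} then give $|X_{i'}(t)-c_{n-1}(w)_{i'}|\le\frac14$. Now \eqref{eq:round} yields \eqref{eq:claim}.

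Assertion (i) follows from \eqref{eq:valid} and \eqref{eq:claim} at $t=n+1$. For $c\in\{-1,1\}^{m_n}$ define
\[
U_{n,c}=\big\{u\in L^2:\ P_n^*(u)>\tfrac12\ \text{ and }\ c_iP_{n,i}(u)>\tfrac12\text{ for all }i\big\}.
\]
By \eqref{eq:valid}, $u(n+1)\in U_{n,c_n(w)}$. Conversely, suppose that $u(t)\in U_{n,c}$ for some $t\ge0$. By \eqref{eq:timer} we have $t\le\Theta_n$, so \eqref{eq:valid} and \eqref{eq:claim} apply. They give $c_i\,\chi_n(t)\,c_n(w)_i>\frac14$ for every $i$. Hence $c=c_n(w)$, which proves (ii).

\smallskip
\emph{Computability.} Let $\nu$ be computable. The bounds \eqref{eq:family} for $\cK_0$ are explicit, and those for $\cK_g$ follow from them and from $H_g$. The functions $\Phi$ to which we applied Lemma~\ref{L:clock} are computable, so their polynomial approximations can be computed. By Remark~\ref{R:effective}, $h_g$, $k_g$ and $\Gamma_g$ are computable uniformly in $g$. The cutoffs and the numbers $\Theta_n$, $t_1$ and $\varepsilon_\ell$ are fixed by explicit inequalities. The bound $\|h_g\|_{g+5}\le2^{-g}\varepsilon_0$ gives an effective rate of convergence of $H_g$ to $H$ in $\cS$.

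Taking $\TM$ universal, the last assertions of the theorem follow from Section~\ref{sec:Turing} and the undecidability of the halting problem. \qed

\begin{remark}
The algorithm that produces $H$ uses the transition table and a priori upper bounds. It never runs the machine. Stage $n$ applies the local rule to whatever it finds in the registers of stage $n-1$, for any datum that obeys the same bounds and \eqref{eq:ref}.
\end{remark}

\begin{remark}
By shrinking the $\rho_j$ and using higher seminorms in requirement (3), we can place $H$ and all the $b_w$ in any given neighbourhood of $0$ in $\cS$. Universal computation therefore occurs arbitrarily close to the fluid at rest.
\end{remark}

\section*{Conclusion}

The unforced Navier-Stokes equations in Euclidean space simulate any Turing machine, step by step, from Schwartz data. The simulation is exact for all time under any small enough localized error in the datum, even though such an error may be far larger than all but finitely many of the shells that do the work.

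The price of dissipation is paid in the size of the signal. By \eqref{eq:decay}, a set of velocity fields whose enstrophy is bounded below can be visited by our solutions only during a bounded time. So the records of late steps are necessarily faint. Our field $H$ is also not compactly supported, and we make no claim of efficiency. The solutions are small and regular, so the theorem says nothing about blow-up.

Two questions are left open here. The first is whether compactly supported data, or the flat torus, allow the same result. The second is whether the particle paths of a single unforced solution of finite energy in $\R^3$ can be Turing complete.

\end{document}
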